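\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tcolorbox,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\poly}{\operatorname{poly}}

\title{Linear-Size Distance-Approximating Minors,\\ with a Tight Exponent for Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(1+\e)$-distance-approximating minor (DAM) of an edge-weighted graph with $k$ terminals is a reweighted minor that keeps all terminal distances within a factor $1+\e$. Chang and Conroy [2025] proved that $n$-vertex minor-free graphs with weights in $[1,\Phi]$ have DAMs of size $k\cdot\poly(\log n,\log\Phi,1/\e)$, and asked whether the dependence on $\Phi$ can be removed.

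We show that the size can be made linear in $k$. Every minor-free graph has a DAM of size $O(k\e^{-4}\log^{O(1)}(2/\e))$. For planar graphs we determine the dependence on $\e$ as well: the worst-case size is $k\cdot\min\{k,\e^{-1/2}\}^{3\pm o(1)}$, and the lower bound holds for all planar emulators, minors or not. In particular, preserving distances exactly can require $k^{4-o(1)}$ vertices. This nearly closes the gap between $\Omega(k^2)$ and $O(k^4)$ left by Krauthgamer, Nguyen, and Zondiner [2014].
\end{abstract}

\tableofcontents

\section{Introduction}

Many algorithms replace a large graph by a small one that has almost the same distances between a few designated vertices. Let $G$ be an undirected edge-weighted graph and $T$ a set of $k$ \emph{terminals}. A weighted graph $H$ containing $T$ is a \emph{$(1+\e)$-emulator} if
\[
d_G(u,v)\le d_H(u,v)\le(1+\e)\,d_G(u,v)\qquad\text{for all }u,v\in T.
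\]
It is a \emph{$(1+\e)$-distance-approximating minor} (DAM) if it is also a minor of $G$; its weights may be chosen freely. The reason to ask for a minor, or at least for a planar emulator of a planar graph, is that the compressed graph stays in the same class and can be compressed again.

For $\e=0$, Krauthgamer, Nguyen, and Zondiner~\cite{KNZ} gave an upper bound of $O(k^4)$ vertices, and a lower bound of $\Omega(k^2)$ for planar graphs. Planar emulators of size $O(k^2)$ exist when all terminals lie on one face~\cite{CO,GHP}. Li, Tan, and Zhang~\cite{LTZ} extended this to $O(f^2k^2)$ for $f$ faces, and asked whether $O(k^2)$ always suffices.

For $\e>0$, Cheung, Goranci, and Henzinger~\cite{CGH} built planar DAMs of size $O(k^2\e^{-2}\log^2k)$. Chang, Krauthgamer, and Tan~\cite{CKT} reached size $k(\log k/\e)^{O(1)}$ with planar emulators that need not be minors. Chang and Conroy~\cite{CC} then obtained DAMs of size $O(k\e^{-7}\log^{30}n\,\log^{13}(n\Phi))$ for $n$-vertex minor-free graphs with weights in $[1,\Phi]$, and left open whether $\Phi$ is needed. To our knowledge these are the best upper bounds, and the best lower bound is the $\Omega(k/\e)$ given by grids~\cite{KNZ}. This leaves the following question.
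\begin{quote}
\emph{Do minor-free graphs have $(1+\e)$-DAMs of size linear in $k$? If so, is $O(k/\e)$ the right bound?}
\end{quote}

\subsection{Main Results}

The first answer is yes, and the second is no.

\begin{theorem}\label{thm:minor}
For every $\e\in(0,1)$, every $K_h$-minor-free graph with arbitrary positive weights and $k$ terminals has a $(1+\e)$-DAM of size $O_h(k\e^{-4}\log^{O(1)}(2/\e))$.
\end{theorem}

For planar graphs our upper and lower bounds match up to a subpolynomial factor. Put $\Psi(x)=2^{\sqrt{\log x\log\log x}}=x^{o(1)}$ for $x\ge16$, and $\Psi(x)=\Psi(16)$ for smaller $x$.

\begin{theorem}\label{thm:planar}
For every $\e\in(0,1)$, every planar graph with arbitrary positive weights and $k$ terminals has a $(1+\e)$-DAM of size $k\e^{-3/2}\,\Psi(1/\e)^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $k\ge2$, $\e\in[0,1)$ and $\kappa=\min\{k,\e^{-1/2}\}$, with $\kappa=k$ if $\e=0$. There is a planar graph with $k$ terminals all of whose planar $(1+\e)$-emulators have at least $k\kappa^3/\Psi(\kappa)^{O(1)}$ vertices.
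\end{theorem}

Together with the $O(k^4)$ bound, these theorems cover the whole range of parameters, and answer the question of~\cite{LTZ} in the negative.

\begin{corollary}
For planar graphs, the worst-case size of a smallest $(1+\e)$-DAM, and that of a smallest planar $(1+\e)$-emulator, are both $k\kappa^{3\pm o(1)}$ as $\kappa\to\infty$. For $\e=0$ both are $k^{4-o(1)}$.
\end{corollary}

The exponent $3/2$ also governs noncrossing Steiner spanners in the Euclidean plane, as shown by Bhore et al.~\cite{Bhore}. Their lower bound concerns straight-line drawings with Euclidean edge lengths, whereas an emulator may choose any embedding and any weights.

\begin{remark}
We do not determine the exponent of $1/\e$ for general minor-free graphs: for $h\ge5$ we only place it between $3/2$ and $4$. Our results concern size, and we do not claim the near-linear construction time of~\cite{CC,CKT}.
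\end{remark}

\subsection{Technical Overview}

\paragraph{Removing $n$ and $\Phi$.}
Both~\cite{CKT} and~\cite{CC} apply their constructions to the parts of an $r$-division in order to save time. We use the same device to save size. A graph with $Lk$ edges can be divided into parts with $O(L^2)$ edges while creating only $O(k)$ new terminals. Inside a part, edges of very different weights barely interact, so all logarithmic losses become $\log L$. We can therefore halve the graph at the cost of an error $L^{-\Omega(1)}$. These errors form a geometric series.

\paragraph{Where the exponent $3/2$ comes from.}
Let $\kappa=\e^{-1/2}$, and consider one distance scale in a planar graph. At precision $\e$, the distances among two short paths and $\kappa$ terminals can be written down with about $\kappa^2$ bits. A family of paths none of which is dispensable stores one bit per path, so about $\kappa^2$ paths preserve all these distances. We split the graph into about $k/\kappa$ regions with $\kappa$ terminals each. Each region contributes about $\kappa^2$ paths and $\kappa^4$ crossings, for a total of $k\kappa^3$.

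\paragraph{Crossings between scales.}
As Chang and Conroy point out, a long path may cross many short ones. In planar graphs we handle the scales in increasing order and put a random sample of the old paths into each separator. The rest of the separator then cuts few old paths. In minor-free graphs we use a version of their detours in which a path only detours along paths that are already present.

\paragraph{The lower bound.}
We draw $k^{2-o(1)}$ horizontal curves with few distinct endpoints, such that any two have a terminal between them on each side of the center. We add a vertical copy of this family. The metric forces every planar emulator to keep each terminal on the correct side of each curve. Then no two horizontal curves can meet a vertical curve at the same vertex, and a $k^{2-o(1)}\times k^{2-o(1)}$ grid survives. The nested lattices that define the curves are inspired by constructions of long monotone paths in arrangements~\cite{Mat,BRSSS}.

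\paragraph{Paper Outline.}
Section~\ref{S:framework} derives the upper bounds from four lemmas, which are proved in Sections~\ref{S:thin}--\ref{S:boot}. Section~\ref{S:lower} proves the lower bound and can be read directly after Section~\ref{S:prelim}.

\section{Preliminaries}\label{S:prelim}

Logarithms are base $2$. The length of a path $P$ is $|P|$, and $P[x,y]$ is its subpath from $x$ to $y$. Hidden constant factors may depend on the excluded minor; exponents written $O(1)$ do not.

\paragraph{Geodesics.}
We break ties by an infinitesimal perturbation of the weights, and call the resulting unique shortest paths \emph{geodesics}. Subpaths of geodesics are geodesics. Hence two geodesics are disjoint or meet in a subpath, and the geodesics from one vertex form a tree.

\paragraph{Preservers.}
A \emph{$(1+\e)$-preserver} is a subgraph of $G$, with the original weights, that is a $(1+\e)$-emulator. We measure it by its \emph{cycle rank} $\beta$, the number of edges outside a spanning forest. Adding a geodesic to a union of geodesics raises $\beta$ by at most the number of them that it meets. So the cycle rank of a union of geodesics is at most the number of intersecting pairs.

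\begin{observation}\label{obs:reduce}
A $(1+\e)$-preserver $H$ yields a $(1+\e)$-DAM with at most $3(\beta(H)+k)$ edges.
\end{observation}
\begin{proof}
Repeatedly delete non-terminals of degree at most $1$, suppress non-terminals of degree $2$ (adding the two weights), and drop the heavier of two parallel edges. This keeps the terminal distances and does not raise $\beta$. If $n'$ vertices and $m'$ edges remain, then $3(n'-k)\le 2m'$ and $m'\le\beta(H)+n'$.
\end{proof}

An instance $(G,T,\delta)$ is \emph{$Z$-bounded}, for $Z\ge16$, if $G$ is connected, has at most $Z$ vertices and has weights in $[1,Z]$, and $1/Z\le\delta<1$. We write $\tilde O(x)$ for $O(x\log^{O(1)}Z)$ and $\hat O(x)$ for $x\,\Psi(Z)^{O(1)}$.

\paragraph{Separators.}
We use three known results.
\begin{itemize}
\item[(S1)] In a planar graph with a rooted spanning tree and nonnegative vertex weights, there are three paths to the root whose removal leaves components of at most half the total weight~\cite{LT,Tho}.
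\item[(S2)] A connected $n$-vertex $K_h$-minor-free weighted graph has a \emph{separator hierarchy} with $O_h(\log n)$ levels~\cite{AG}; we use the formulation of~\cite[Section~2]{CC}. This is a rooted tree of vertex sets $R$, with root $V(G)$. Each $R$ has a path $S_R$ that is a shortest path in $G[R]$, and the children of $R$ are the components of $G[R]-S_R$.
\item[(S3)] For every $r\ge1$, the $m$ edges of a $K_h$-minor-free graph can be partitioned into parts with $O(r)$ edges each, so that the vertices shared by several parts number $O_h(m/\sqrt r)$, counted with multiplicity~\cite{Fre,AST}.
\end{itemize}

\section{A framework for linear-size minors}\label{S:framework}

The first lemma shows that it is enough to treat bounded instances.

\begin{lemma}[Bootstrapping Lemma]\label{lem:boot}
Let $\cG$ be a proper minor-closed class, $c\ge1$ a constant, and $\psi\in\{\log,\Psi\}$. Suppose that every $Z$-bounded instance in $\cG$ has a $(1+\delta)$-preserver of cycle rank $O(k\delta^{-c}\psi(Z)^{O(1)})$. Then, for all $\e\in(0,1)$, every graph in $\cG$ has a $(1+\e)$-DAM of size $O(k\e^{-c}\psi(16/\e)^{O(1)})$.
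\end{lemma}

\begin{lemma}[Minor-Free Lemma]\label{lem:minor}
Every $Z$-bounded $K_h$-minor-free instance has a $(1+\delta)$-preserver of cycle rank $\tilde O(k\delta^{-4})$.
\end{lemma}

\begin{lemma}[Planar Lemma]\label{lem:planar}
Every $Z$-bounded planar instance has a $(1+\delta)$-preserver of cycle rank $\hat O(k\delta^{-3/2})$.
\end{lemma}

Theorems~\ref{thm:minor} and~\ref{thm:planar} follow at once. In the last two lemmas it suffices to obtain stretch $1+\tilde O(\delta)$, because dividing $\delta$ by a polylogarithmic factor does not change the bounds. The rest of this section proves the Planar Lemma from two ingredients.

\subsection{Ingredients for planar graphs: Thinning and splitting}

Fix a $Z$-bounded planar instance, and put $\kappa=\delta^{-1/2}$ and $\tau=\lceil\Psi(Z)\rceil$.

\begin{lemma}[Thinning Lemma]\label{lem:thin}
Let $A$ be a geodesic of length at most $\ell$. Let $B$ be either such a geodesic or a set of at most $2\kappa$ vertices. Let $\cF$ be a family of geodesics of length at most $\ell$, each with one end in $A$ and the other in $B$. Then there are $\tilde O(\kappa^2)$ subpaths of members of $\cF$ which, together with $A$ and $B$, connect the ends of every $P\in\cF$ by a path of length at most $|P|+\delta\ell$.
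\end{lemma}

Attach a new leaf $r$ to $G$, and take the tree of geodesics rooted at $r$. For a scale $\ell$, a \emph{band} is a set $\{v\ne r: a\le d_G(r,v)<a+4\ell\}$, as in~\cite{Tho}. A subset $C$ of a band is \emph{anchored} if some connected set $K$, disjoint from $C$, contains every vertex outside $C$ that is the parent of a vertex of $C$. A band is anchored by $r$ together with the vertices closer to $r$ than the band. Every component of an anchored set is anchored.

Let $\cQ$ be a multiset of geodesics of length at most $4\ell$, with at most $\mu\ge1$ of them through any vertex. The \emph{fragments} of a vertex set $C$ are the maximal subpaths of members of $\cQ$ that lie in $C$. Let $q(C)$ be their number. Let $\chi(C)$ be the number of pairs of members whose intersection is nonempty and contained in $C$.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Every anchored set $C$ contains $O(\tau\log\tau)$ geodesics of length at most $4\ell$, called its \emph{windows}, whose removal leaves an anchored set $C'$ with the following properties.
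\begin{itemize}
\item \textnormal{[Balance.]} Every component of $C'$ has at most $|T\cap C|/\tau$ terminals.
\item \textnormal{[Few fragments.]} $q(C')\le\tilde O(q(C))+O(\tau)\cdot\bigl(\mu+\sqrt{\chi(C)}\bigr)$.
\end{itemize}
\end{lemma}

\subsection{Constructing a planar preserver}

If $k\le\kappa$, the geodesics between terminals form a preserver of cycle rank at most $k^4\le k\kappa^3$. So assume that $s=k/\kappa>1$. Call a set \emph{heavy} if it has more than $\kappa$ terminals.

We maintain a multiset $\cQ$ of geodesics and a set of \emph{loose} edges, both initially empty. For each $\ell=1,2,4,\ldots$ up to $2Z^2$ we run two rounds. During a round, fragments refer to $\cQ$ as it was when the round began.

\begin{tcolorbox}
\textbf{One round.}
\begin{enumerate}
\item \emph{Bands.} Choose an offset $o$, from $[0,\ell)$ in the first round and from $[2\ell,3\ell)$ in the second. Cut the graph into bands at the distances $o+4\ell j$, $j\in\mathbb Z$. Choose $o$ so that the bands have at most $5|\cQ|$ fragments in total. The \emph{demands} are the geodesics between terminals that have length in $(\ell/2,\ell]$ and lie in one band.
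\item \emph{Regions.} The heavy bands are the heavy regions of depth $0$. Apply Lemma~\ref{lem:split} to each heavy region $C$, and make the heavy components of $C'$ its heavy children. Merge the other components that contain a terminal into \emph{leaf} children with at most $2\kappa$ terminals, all but one of which have more than $\kappa$. Merge the non-heavy bands into leaves of depth $0$ in the same way.
\item \emph{Pieces.} Cut each demand into pieces assigned to regions, as described below.
\item \emph{Thinning.} In each region $C$, select the windows and all pieces that are whole demands of a leaf. Group the other pieces by the windows on which they end. Select the subpaths given by Lemma~\ref{lem:thin} for each group, with length bound $4\ell$. If a selected path has an end outside $C$, remove that end and make its edge loose. Add the selected paths to $\cQ$.
\end{enumerate}
\end{tcolorbox}

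The offset in Step 1 exists by averaging: a random offset separates the ends of an edge of weight $w$ with probability at most $w/\ell$, and members of $\cQ$ have length at most $4\ell$.

In Step 3, send a demand $P$ down the hierarchy until it reaches a leaf or meets a window of a heavy region $C$. In the first case $P$ is a piece of that leaf. In the second case, let $x$ and $y$ be its first and last vertices on windows of $C$, and make $P[x,y]$ a piece of $C$.

Each of the two remaining subpaths runs from a terminal $u$ to a vertex $z$ on a window. Unless $u=z$, it lies, apart from $z$, in one child, and we send it down. Whenever it meets the windows of a heavy region, first at $z'$, we cut off $P[z',z]$ as a piece of that region and replace $z$ by $z'$. What reaches a leaf is a piece of that leaf.

Thus a piece of a heavy region $C$ joins a window of $C$ to a window of $C$ or of an ancestor. A piece of a leaf is a whole demand, or joins one of the leaf's at most $2\kappa$ terminals to a window of an ancestor. Every piece lies in its region, except possibly for one end. The hierarchy has $J=O(\log Z/\log\tau)$ levels, and $(\log Z)^{O(J)}=\hat O(1)$.

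Let $H$ be the final union of $\cQ$ and the loose edges.

\begin{claim}
$H$ is a $(1+O(J\delta))$-preserver.
\end{claim}
\begin{proof}
Take a geodesic between terminals of length in $(\ell/2,\ell]$. The band boundaries of the two rounds for $\ell$ are more than $\ell$ apart, so it is a demand in one of them. It has at most $2J+1$ pieces, and $H$ connects the ends of each with additive error at most $4\delta\ell$.
\end{proof}

\begin{claim}
$\beta(H)=\hat O(k\kappa^3)$.
\end{claim}
\begin{proof}
At each depth the regions are disjoint, at most $s$ are heavy, and $O(s)$ are leaves. Each region has $\hat O(1)$ groups, so it selects $\hat O(\kappa^2)$ paths. There are $O(\log Z)$ rounds. Hence $\cQ$ and the set of loose edges both have size $\hat O(s\kappa^2)$, and throughout we may take $\mu=\hat O(\kappa^2)$.

Let $\chi$ be the final number of intersecting pairs in $\cQ$. Two paths of the same round meet only if their regions are nested, which accounts for $\hat O(s\kappa^4)$ pairs. A path selected in $C$ meets at most $q(C)$ paths of earlier rounds.

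Fix a round, and let $f_j$ be the sum of $q(C)$ over its regions of depth $j$. Then $f_0\le5|\cQ|$. The values $\chi(C)$ at one depth sum to at most $\chi$. So Lemma~\ref{lem:split} and the Cauchy--Schwarz inequality give
\[
f_{j+1}\le\tilde O(f_j)+O(\tau)\bigl(s\mu+\sqrt{s\chi}\bigr).
\]
Since $(\log Z)^{O(J)}=\hat O(1)$, every $f_j$ is $\hat O(s\kappa^2+\sqrt{s\chi})$. Summing over depths and rounds,
\[
\chi\le\hat O\bigl(s\kappa^4+\kappa^2\sqrt{s\chi}\bigr),
\]
and so $\chi=\hat O(s\kappa^4)=\hat O(k\kappa^3)$. Each loose edge adds at most $1$ to the cycle rank.
\end{proof}

The two claims prove Lemma~\ref{lem:planar}.

\section{Proof of Lemma~\ref{lem:thin}: Thinning}\label{S:thin}

We first build a tree $\Gamma$ of total length at most $3\ell$. If $B$ is a vertex set, let $\Gamma=A$ and $U=B\setminus A$. Otherwise let $U=\varnothing$ and $\Gamma=A\cup B$; if $A$ and $B$ are disjoint, add to $\Gamma$ a minimal subpath of a member of $\cF$ that joins them.

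A member of $\cF$ meets each of the at most three geodesics forming $\Gamma$ in a subpath. Outside $\Gamma$ it therefore consists of at most two \emph{arcs}. Each arc runs from $U\cup\Gamma$ to $\Gamma$ and is internally disjoint from $\Gamma$. It suffices to select $\tilde O(\kappa^2)$ arcs that, with $\Gamma$, connect the ends of every arc with additive error $\delta\ell/2$. If $\Gamma$ is a single vertex, there are at most $2\kappa$ arcs and we select them all.

Otherwise cut the plane open along $\Gamma$. This doubles each edge of $\Gamma$ and creates a face bounded by a cycle $O$ of length at most $6\ell$. The arcs survive, and walks in the new graph project to walks of the same length in $G$. For a set $\cS$ of arcs, let $G_\cS$ be the union of $O$ and $\cS$. Say that $\cS$ \emph{serves} an arc $P$ if the ends of $P$ are at distance at most $|P|+\delta\ell/2$ in $G_\cS$.

Take $\delta\ell/(c\log Z)$ as the unit of length, for a large constant $c$. Subdivide $O$ by equally spaced portals $x_1,\ldots,x_N$ at spacing at most $1$, where $N=\Theta(\ell)=\tilde O(\kappa^2)$ is a power of two.

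\subsection{Encoding the distances}

Monge structure and the behavior of distance differences along a face are standard tools for compressing planar metrics~\cite{AGMW,LP}. We need an approximate version.

\begin{claim}\label{clm:monge}
Let $M$ be a $p\times q$ matrix with $p,q\le N$ and entries of absolute value $O(N)$. Suppose $|M_{i,j+1}-M_{i,j}|\le1$ and
$\Delta_{ij}:=M_{i+1,j+1}-M_{i+1,j}-M_{i,j+1}+M_{i,j}\ge0$ for all $i,j$.
Then $O((p+q)\log^2N)$ bits determine every entry up to $\pm O(\log N)$.
\end{claim}
\begin{proof}
Store the first row and column, rounded to integers. For each dyadic interval $I$ of rows, the function $\phi_I(j)=\sum_{i\in I,\,j'<j}\Delta_{ij'}$ is nondecreasing. Store the pair $(I,j)$ for each unit increase of $\lfloor\phi_I\rfloor$. The sum of all $\Delta_{ij}$ telescopes to at most $2q$, and each row lies in $O(\log N)$ dyadic intervals, so we store $O(q\log N)$ pairs. Finally, $M_{i,j}-M_{i,1}-M_{1,j}+M_{1,1}$ is a sum of $O(\log N)$ values $\phi_I(j)$.
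\end{proof}

\begin{claim}\label{clm:code}
There is $b=\tilde O(\kappa^2)$ such that each $G_\cS$ has a code of $b$ bits that determines all distances from $U\cup O$ to $O$ up to $\pm\delta\ell/5$.
\end{claim}
\begin{proof}
Let $d$ be the distance in $G_\cS$. Record which vertices of $U$ belong to $G_\cS$, and ignore the others. All relevant distances are then $O(N)$. By the choice of $c$, it suffices to encode distances to portals with error $O(\log N)$.

\emph{Portal to portal.} For two sibling dyadic intervals $I<I'$ of indices, consider the matrix $d(x_i,x_j)$ with $i\in I$ and $j\in I'$. Any path from $x_i$ to $x_j$ meets any path from $x_{i+1}$ to $x_{j+1}$. Exchanging their tails gives $\Delta_{ij}\ge0$, so Claim~\ref{clm:monge} applies. These matrices cover all pairs of distinct portals and cost $O(N\log^3N)$ bits in total.

\emph{From $U$ to the portals.} Let $s_u(j)=d(u,x_{j+1})-d(u,x_j)\in[-1,1]$. For $u,v\in U$ put $g(z)=d(v,z)-d(u,z)$. If $z'$ lies on a shortest path from $u$ to $z$, then $g(z')\ge g(z)$. So every set $\{g>\theta\}$ is connected, and symmetrically so is $\{g<\theta\}$. These two sets are disjoint, so they cannot interleave on $O$. Hence $g$ is monotone along both arcs of $O$ between its maximum and its minimum on $O$. It follows that $s_u(j)-s_v(j)$ changes sign at most twice, ignoring zeros.

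For each $j$, sort $U$ by $s_u(j)$, breaking ties by the order at $j-1$. Each pair swaps at most three times. So there are $O(\kappa^2)$ maximal runs of indices during which a vertex keeps the same rank.

Let $M_{i,j}$ be the sum, over $j'<j$, of the $i$th smallest of the values $s_u(j')$. This matrix satisfies Claim~\ref{clm:monge}, and we store its code. If $u$ has rank $i$ from $j_0$ to $j-1$, then
\[
d(u,x_j)=d(u,x_{j_0})+M_{i,j}-M_{i,j_0}.
\]
It thus suffices to store $u$, $i$, $j_0$ and $\lfloor d(u,x_{j_0})\rfloor$ for each run.
\end{proof}

\subsection{From codes to paths}

Call a set of arcs \emph{irredundant} if no member is served by the other members. Such a set has at most $b$ members. Indeed, let $\cS\ne\cS'$ be two of its subsets, with $P\in\cS\setminus\cS'$. The ends of $P$ are at distance at most $|P|$ in $G_\cS$, and more than $|P|+\delta\ell/2$ in $G_{\cS'}$. So all subsets have different codes.

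We finish with the sampling argument of G\"artner and Welzl~\cite{GW}. Suppose that more than $2b$ arcs are not yet served, and choose $2b+1$ of them at random, in random order. Those that are not served by the other $2b$ form an irredundant set. So the last one is served by the first $2b$ with probability more than $1/2$. Hence some $2b$ arcs serve at least half of the unserved arcs, and we select them.

There are $O(Z^2)$ arcs, so after $O(\log Z)$ repetitions at most $2b$ remain, and we select those too. This proves Lemma~\ref{lem:thin}.

\section{Proof of Lemma~\ref{lem:split}: Splitting}\label{S:split}

Write $q=q(C)$, and let $K$ anchor $C$. The \emph{ray} of a set $X$ from $v\in X$ is the maximal path in $X$ that starts at $v$ and follows parents. A ray inside a band is a geodesic of length at most $4\ell$. If $q=0$, skip the sampling and anchoring steps.

\paragraph{Sampling.}
Let $e$ be the number of intersecting pairs of fragments. In at most $2\mu q$ of them, one fragment contains an end of the other. In any other pair, the intersection is interior to both fragments, so it is the entire intersection of the two members of $\cQ$. There are at most $\chi(C)$ such pairs. Since also $e\le q^2$,
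\[
e/q\le2\mu+\min\{\chi(C)/q,\;q\}\le2\mu+\sqrt{\chi(C)}.
\]

Sample $\tau$ fragments independently and uniformly. Each meets $1+2e/q$ fragments in expectation. There are at most $Z^2$ paths in $C$ that follow parents. One that meets more than $4q\ln Z/\tau$ fragments avoids the sample with probability at most $Z^{-4}$, as in the usual $\e$-net argument~\cite{HW}. By Markov's inequality and a union bound, we can fix a sample such that:
\begin{itemize}
\item[(i)] the sampled fragments have $O(\tau)(\mu+\sqrt{\chi(C)})$ intersections with fragments in total; and
\item[(ii)] every ray of a subset of $C$ that avoids the sample meets at most $4q\ln Z/\tau$ fragments.
\end{itemize}
The sampled fragments are windows. Let $C_1$ be the rest of $C$.

\paragraph{Anchoring.}
For each sampled fragment, take its vertex $v$ closest to $r$. If the parent of $v$ lies in $C_1$, make the ray of $C_1$ from that parent a window. Following parents from $v$, we stay on windows until we reach $K$, or a sampled fragment with a vertex closer to $r$ than $v$. By induction, $K$ and the windows together are connected. So they anchor what remains of $C$.

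\paragraph{Balancing.}
Let $X$ be a remaining component with more than $|T\cap C|/\tau$ terminals. Contract its anchor to one vertex. The parent edges then form a spanning tree of a planar graph on $X$ and that vertex. By (S1), three rays of $X$ split it into components with at most half of its terminals. Make these rays windows and add them to the anchor. After $\lceil\log\tau\rceil$ passes, each treating at most $\tau$ components, [Balance] holds. We have used $O(\tau\log\tau)$ rays.

\paragraph{Counting fragments.}
A window meets a fragment in a subpath. So a fragment that meets $w$ windows breaks into at most $w+1$ fragments of $C'$. By (i) and (ii),
\[
q(C')\le q+O(\tau)\bigl(\mu+\sqrt{\chi(C)}\bigr)+O(\tau\log\tau)\cdot 4q\ln Z/\tau .
\]
This proves Lemma~\ref{lem:split}.

\section{Proof of Lemma~\ref{lem:minor}: Minor-free graphs}\label{S:minor}

This proof follows the portals and detours of~\cite{CC}, without their recursion on proxy pairs. Take the hierarchy (S2), with $J$ levels, and call its sets regions. We may assume $8J^2\delta\le1$.

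A \emph{scale} is a power of two $\Delta\in[1,2Z^2]$, and a path has scale $\Delta$ if its length is in $(\Delta/2,\Delta]$. For each scale, cut each $S_R$ into \emph{intervals} of length $\delta\Delta$, and call the first vertex in each interval a \emph{portal}. Since $S_R$ is a shortest path in $G[R]$,
\begin{equation}\label{eq:intervals}
\text{a subset of $S_R$ with diameter $x$ in $G[R]$ meets $O(1+x/(\delta\Delta))$ intervals.}
\end{equation}

\subsection{Requests and jobs}

Consider a terminal $u$, a region $R\ni u$, and a scale-$\Delta$ portal $p$ of $S_R$ within distance $2\Delta$ of $u$ in $G[R]$. Call the geodesic of $G$ from $u$ to $p$ a \emph{request}. By~\eqref{eq:intervals} there are $\tilde O(k/\delta)$ requests. A geodesic $P$ between terminals meets $S_R$, where $R$ is the lowest region containing it. Both of its ends have a request to the portal of that interval, at the scale of $P$. These two requests have total length at most $(1+4\delta)|P|$. So it suffices to preserve the requests.

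A \emph{bridge} of $R$ consists of a \emph{body} followed by one edge. The body is a shortest path in $G[R]$ that meets $S_R$ exactly in its first vertex. The edge leads to $S_{R'}$ for a proper ancestor $R'$.

Given a request, let $R$ be the lowest region containing it. Replace the part between its first and last vertices on $S_R$ by the subpath of $S_R$, which has the same length. The part strictly before the first such vertex, if nonempty, has a lowest containing region $R_1$ below $R$. Treat it in the same way with $S_{R_1}$. What follows its last vertex on $S_{R_1}$ forms a bridge, and we continue with what precedes its first one. Treat the other end of the request symmetrically.

The request becomes a concatenation of $O(J)$ bridges and subpaths of separators. \emph{Mark} the ends of all of them.

Among the bridges with the same $R$, $R'$, scale and pair of end intervals, keep only a shortest one. Any of these bridges can be replaced by the kept one and two moves along separators between marked vertices. This costs a factor of at most $1+4\delta$.

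The \emph{jobs} of $R$ are the subpaths of $S_R$ between consecutive marked vertices, and the bodies of the kept bridges of $R$. There are $\tilde O(k/\delta)$ jobs in total. It suffices to build a subgraph $X$ that contains the marked vertices and the last edges of the kept bridges, and that preserves each job up to a factor $1+8J^2\delta$.

\subsection{Inserting the jobs}

Process the regions by increasing depth. In region $R$, first add the marked vertices of $S_R$ to $X$. Then insert the jobs on $S_R$. Finally insert the bodies by decreasing scale, adding the last edge of each bridge after its body.

Inserting a job $P$ at depth $j$ will \emph{retain} some of its vertices, including both ends, and divide them into at most $J$ \emph{sections}. Retained vertices lie in $X$, and we maintain:
\begin{itemize}
\item[(a)] $d_X(x,y)\le|P[x,y]|$ for $x,y$ in the same section;
\item[(b)] $d_X(x,y)\le(1+8Jj\delta)|P|\le2|P|$ for all retained $x,y$.
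\end{itemize}

Let $P$ be a job of $R$. Call an earlier kept bridge of $R$ or of an ancestor \emph{small} if its scale is at most $\delta|P|$, and \emph{large} otherwise. By the order of insertion, small bridges belong to proper ancestors. Each section of a large bridge forms a \emph{group}. For each proper ancestor $R'$, the vertices retained by its small bridges form one more group. Every vertex of $P$ that is already in $X$ is an end of $P$ or lies in a group.

Walk along $P$. If the current vertex lies in an unused group, jump to the last vertex of $P$ in that group, and declare the group used. Otherwise add the next edge of $P$ to $X$ and traverse it. Retain the vertices visited, and start a new section after each jump through a group of small bridges.

\paragraph{Stretch.}
Suppose we jump from $x$ to $y$ through a section of a body $Q$. Then $d_X(x,y)\le|Q[x,y]|\le|P[x,y]|$, since $Q$ is a shortest path in a region containing $P$. This proves (a).

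Suppose instead that we jump through the small bridges of $R'$. Let $x',y'\in S_{R'}$ be the first vertices of the bridges that retained $x$ and $y$. They are within $\delta|P|$ of $x$ and $y$ in $G[R']$, and by (b) within $2\delta|P|$ in $X$. Hence $|S_{R'}[x',y']|\le|P[x,y]|+2\delta|P|$. This subpath is a union of jobs of depth less than $j$. With $\alpha=1+8J(j-1)\delta\le2$ we get
\[
d_X(x,y)\le4\delta|P|+\alpha\bigl(|P[x,y]|+2\delta|P|\bigr)\le\alpha|P[x,y]|+8\delta|P|.
\]
There are fewer than $J$ such jumps, which proves (b).

\paragraph{Cycle rank.}
A new edge closes a cycle only if it arrives at a vertex already in $X$. That vertex is the last vertex of $P$, or it lies in an unused group and triggers a jump. So it remains to count the groups that meet $P$.

Fix regions $R'\supseteq R$ and $R''$, and a scale $\Delta>\delta|P|$. Consider the kept bridges of this scale from $S_{R'}$ to $S_{R''}$ whose bodies meet $P$. Their first vertices have diameter at most $|P|+2\Delta$ in $G[R']$, so by~\eqref{eq:intervals} they lie in $O(\delta^{-2})$ intervals. Those starting in one interval have last vertices of diameter at most $3\Delta$ in $G[R'']$, and these lie in $O(\delta^{-1})$ intervals. Thus $\tilde O(\delta^{-3})$ groups meet $P$. Summing over the jobs gives $\beta(X)=\tilde O(k\delta^{-4})$, which proves Lemma~\ref{lem:minor}.

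\section{Proof of Lemma~\ref{lem:boot}: Bootstrapping}\label{S:boot}

We first remove the weights from the bound, by the familiar method of contracting light edges and deleting heavy ones. This leaves a constant fraction of the edges untouched.

\begin{claim}\label{clm:weights}
Let $G\in\cG$ have $m\ge1$ edges with arbitrary positive weights, and let $\delta\in(0,1)$. Then $G$ has a $(1+2\delta)$-DAM with at most $m/4+O(k\delta^{-c}\psi(16m/\delta)^{O(1)})$ edges.
\end{claim}
\begin{proof}
Let $B=2m/\delta$, and give an edge of weight $w$ the \emph{class} $\lfloor\log_Bw\rfloor$. Choose a residue modulo $12$ whose classes contain at most $m/12$ edges. Call these edges \emph{buffer edges}, and let $i$ range over the integers with this residue.

Let $G_{<j}$ be the spanning subgraph formed by the classes below $j$. Obtain $G_i$ from $G_{<i+13}$ by contracting $G_{<i}$, dropping loops and heavier parallel edges. After scaling, each component of $G_i$ is $B^{13}$-bounded.

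Let $T_i$ consist of the images of terminals in those components of $G_i$ that contain at least two such images. Let $t_j$ be the number of components of $G_{<j}$ that contain a terminal. Then $|T_i|\le2(t_i-t_{i+13})\le2(t_i-t_{i+24})$, and so $\sum_i|T_i|\le4k$. Let $H_i$ be the preserver of $(G_i,T_i)$ given by the hypothesis, applied to each component.

Take the edges of $H_i$ of class below $i+12$. Add further edges of $G_i$ of class below $i+12$, without creating cycles, for as long as possible. Call the result $E_i$. Then $|E_i|\le\beta(H_i)+\rho_i$, where $\rho_i$ is the drop in the number of components from $G_{<i}$ to $G_{<i+12}$.

Let $H$ consist of all the sets $E_i$ and all buffer edges. By induction on $i$, the edges of $H$ of class below $i$ form the same components as $G_{<i}$. The numbers $\rho_i$ sum to the size of a spanning forest of $G$. Therefore $\beta(H)\le m/12+\sum_i\beta(H_i)$.

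Consider two terminals at distance $D\in[B^{i+1},B^{i+13})$. Their shortest path lies in $G_{<i+13}$, so $H_i$ joins their images by a path of length at most $(1+\delta)D$. All edges of this path are in $H$. It extends to a path between the terminals using edges of $H$ of class below $i$, whose total weight is at most $mB^i\le\delta D$. So $H$ is a $(1+2\delta)$-preserver, and Observation~\ref{obs:reduce} completes the proof.
\end{proof}

Now let $G$ have $m=Lk$ edges, with $L\ge16$. Apply (S3) with $r=L^2$. Give each part its own terminals and its shared vertices as terminals; there are $O(k)$ of these over all parts. Replace each part by its DAM from Claim~\ref{clm:weights}. The result is a minor of $G$. It is a $(1+2\delta)$-DAM, since a shortest path between terminals splits at shared vertices into paths inside parts.

For $\delta\ge1/L$ and suitable constants $a,C\ge1$, this DAM has at most
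\[
m/4+Ck\delta^{-c}\psi(L)^a
\]
edges. Choose $\delta=\delta(L):=(4C\psi(L)^a/L)^{1/c}$, which is at least $1/L$. Then at most $m/2$ edges remain.

Repeat this step while $L>L_0$. If $L_0$ is at least a large constant, then $\psi(L)^a/\sqrt L$ is decreasing for $L\ge L_0$. So $\delta(L)\le\delta(L_0)(L_0/L)^{1/(2c)}$. Since $L$ at least halves in each step, the errors sum to $O(\delta(L_0))$.

Take the least such $L_0$ for which $\delta(L_0)$ is at most a sufficiently small constant times $\e$. The total stretch is then at most $1+\e$. Because $\psi$ is subpolynomial, $L_0=O(\e^{-2c})$. Hence $L_0=O(\e^{-c}\psi(L_0)^a)=O(\e^{-c}\psi(16/\e)^{O(1)})$. The final minor has at most $L_0k$ edges, which proves Lemma~\ref{lem:boot}.

\section{Lower bound for planar emulators}\label{S:lower}

We prove Theorem~\ref{thm:lower}. Fix integers $m\ge2$ and $L\ge1$. Put $M=m^{2L}$ and $B=(L+2)m$, and let $\Sigma$ be the square $[-L-1,L+1]^2$.

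\subsection{Tracks and guards}

\begin{lemma}\label{lem:tracks}
The strip $|y|<1/2$ of $\Sigma$ contains $M$ piecewise linear $x$-monotone curves from the left side to the right side, called \emph{tracks}, and a set of points, called \emph{guards}, with the following properties.
\begin{itemize}
\item[(a)] Two tracks share at most one point, and they cross there unless it is an endpoint. Over $[-1,1]$ the tracks are disjoint horizontal segments.
\item[(b)] No guard lies on a track. If $P$ is below $P'$ at $x=0$, then some guard with $x\le-1$ and some guard with $x\ge1$ lie above $P$ and below $P'$.
\item[(c)] There are $O(mB^L)$ endpoints and guards in total.
\end{itemize}
\end{lemma}
\begin{proof}
There is one track $P$ for each sequence $(y_1,s_1),\ldots,(y_L,s_L)$ of pairs from $\{0,\ldots,m-1\}^2$. For each integer $x$ with $|x|\le L+1$, define
\[
v_i(x)=y_i+s_i\,\theta_i(x),\qquad
\theta_i(x)=\begin{cases}x&\text{if }|x|>i,\\ 1/m&\text{if }|x|\le i.\end{cases}
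\]
The height of $P$ at $x$ is $\sum_iK^{-i}v_i(x)$, and we interpolate linearly between integers. For each track and each $x=\pm j$ with $1\le j\le L$, place a guard over $x$ at height
\[
\sum_{i\le j}K^{-i}v_i(x)+K^{-j}/(2m).
\]
All coefficients of the powers $K^{-i}$ are bounded multiples of $1/(2m)$. So for large $K$, heights have absolute value below $1/2$ and compare lexicographically by their coefficients.

Let the sequences of $P$ and $P'$ first differ at position $j$. The difference of their $j$th coefficients is $\Delta y+\Delta s\,\theta_j(x)$. It is monotone in $x$. It is nonzero for $|x|\le j$, because $|\Delta s|<m$, and it vanishes for at most one other integer $x$. Wherever it is nonzero, it gives the sign of the difference in height. Also, every $\theta_i$ equals $1/m$ at $x=-1,0,1$. This proves (a).

If $P$ is below $P'$ at $x=0$, then the $j$th coefficient of $P'$ exceeds that of $P$ by at least $1/m$ for all $|x|\le j$. So the guards placed for $P$ at $x=\pm j$ lie between the two tracks. The $j$th coefficient of such a guard is not a multiple of $1/m$, so it lies on no track. This proves (b).

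For a fixed $x$ with $|x|>i$, the coefficient $v_i(x)$ takes at most $B$ values. So there are at most $B^L$ endpoints on each side, and at most $B^{j-1}m^2$ guards at each of $x=\pm j$. This proves (c).
\end{proof}

Call these tracks \emph{horizontal}. Reflect them and their guards in the line $y=x$ to obtain \emph{vertical} tracks and further guards. We state definitions and claims for horizontal tracks; they apply to vertical tracks by reflection.

\subsection{The graph}

Let $\gamma>0$ be much smaller than the gaps between distinct endpoints, the gaps between guards and tracks, and the nonzero height differences of tracks at integers. Choose distinct numbers $\gamma_P\in(0,\gamma)$. Shifting a track $P$ up and down by $\gamma_P$ gives its upper and lower \emph{cut}.

The shift affects the comparison of two tracks only at the one exceptional integer in the proof of (a). A horizontal and a vertical cut cross exactly once, in $[-1,1]^2$. So any two of the $4M$ cuts share at most one point, and they cross there.

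The \emph{inner terminals} are the guards, the endpoints of the tracks, and the two points $a^\pm=a\pm(0,\gamma)$ for each left endpoint $a$. Let $z_1,\ldots,z_p$ be the inner terminals on the boundary of $\Sigma$, in cyclic order.

Let $G_0$ be the dual graph of the arrangement of cuts in $\Sigma$. It has a vertex for each cell, and an edge between cells that share an arc of a cut. Attach each inner terminal as a leaf to its cell, and give all edges weight $1$. Let $\sigma(u,v)$ be the number of cuts that separate $u$ from $v$.

\begin{claim}\label{clm:dist}
Distinct inner terminals $u,v$ are at distance $\sigma(u,v)+2$ in $G_0$.
\end{claim}
\begin{proof}
This is a standard property of pseudoline arrangements. Every route must cross each separating cut, so we only need a curve from $u$ to $v$ that crosses each cut at most once.

Add the cuts one at a time. If the current curve meets the new cut more than once, replace the part between the first and last meeting by a curve running alongside the new cut. We can do this so that the new cut is crossed at most once. The old and new parts have the same ends, and each crosses every earlier cut at most once. So they cross the same earlier cuts.
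\end{proof}

Put $D=4M+2$. Obtain the planar graph $G$ from $G_0$ by adding terminals $w_1,\ldots,w_p$, \emph{spokes} $w_iz_i$ of weight $2D$, and \emph{rim edges} $w_iw_{i+1}$ of weight $D$, with indices modulo $p$. Write $d=d_G$. Distances between inner terminals do not change, and are at most $D$. We have $d(w_i,u)=2D+d(z_i,u)$ for every inner terminal $u$. Moreover $d(w_i,w_j)\ge D$ for $i\ne j$, and $d(w_i,w_j)\ge2D$ unless $i$ and $j$ are consecutive.

\subsection{The structure of an emulator}

Let $H$ be a planar $(1+\e)$-emulator of $G$, where $\e\le1/(4D)$. Write $\pi(u,v)$ for the geodesic of $H$ from $u$ to $v$, and $\pi(P)$ for the geodesic between the ends of a track $P$.

We use the exchange argument of~\cite{KNZ} (see also~\cite{LTZ}). Two pairs of terminals, each at distance at most $2D$, \emph{clash} if they can be labeled $uv$ and $u'v'$ so that
\[
d(u,u')+d(v,v')\ge d(u,v)+d(u',v')+2.
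\]
In that case $\pi(u,v)$ and $\pi(u',v')$ are disjoint. Otherwise, exchanging their tails would bound the left side by
\[
(1+\e)\bigl(d(u,v)+d(u',v')\bigr)\le d(u,v)+d(u',v')+1.
\]

Let $H_0$ be the union of the geodesics between inner terminals; call these \emph{inner geodesics}.

\begin{lemma}\label{lem:disk}
After contracting a path ending at each $z_i$, the graph $H_0$ can be drawn in a disk whose boundary it meets exactly in $z_1,\ldots,z_p$, in this order. Under the contraction, inner geodesics remain paths, disjoint ones remain disjoint, and a union of them that is a tree remains a tree.
\end{lemma}
\begin{proof}
Each rim edge or spoke clashes with every rim edge, spoke, or pair $uv$ of inner terminals with which it shares no terminal. The five cases are:
\begin{align*}
d(w_i,w_j)+d(w_{i+1},w_{j+1})&\ge4D &&\text{(two rim edges)},\\
d(w_i,u)+d(w_{i+1},v)&\ge4D &&\text{(rim edge and inner pair)},\\
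d(w_i,w_j)+d(z_i,w_{j+1})&\ge3D+2 &&\text{(spoke and rim edge)},\\
d(w_i,z_j)+d(z_i,w_j)&\ge4D+4 &&\text{(two spokes)},\\
d(w_i,u)+d(z_i,v)&\ge2D+d(u,v)+2 &&\text{(spoke and inner pair)}.
\end{align*}
The last line follows from Claim~\ref{clm:dist} and the triangle inequality for $\sigma$.

So two rim geodesics $\pi(w_i,w_{i+1})$ meet only if they are consecutive, and then in a subpath starting at their common terminal. Their union is therefore a cycle $O$ with a possibly trivial pendant path to each $w_i$. The graph $H_0$ is connected and avoids $O$, so it lies in one of the two disks bounded by $O$.

The geodesic $\pi(w_i,z_i)$ meets only the two rim geodesics at $w_i$, each in an initial subpath. It meets only those inner geodesics that end at $z_i$, each in a final subpath. In particular it meets $H_0$ in a final subpath $I_i$.

Let $Y_i$ be the union of $\pi(w_i,z_i)$ and the pendant path to $w_i$. The sets $Y_i$ are pairwise disjoint, and they meet $O$ in subpaths that appear in cyclic order. Each $Y_i$ contains a path from $O$ to $z_i$ that has only its first vertex on $O$ and ends with $I_i$. These paths lie in the disk, and contracting them gives the drawing.

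On $H_0$ this contracts exactly the paths $I_i$. Any union of inner geodesics meets $I_i$ either not at all or in a subpath containing $z_i$. This gives the remaining statements.
\end{proof}

Identify the boundary of this disk with the boundary of $\Sigma$, matching the points $z_i$. Each $\pi(P)$ divides the disk into two sides, which we name after the sides of $P$ that have the same boundary arcs.

\begin{lemma}\label{lem:sides}
Let $P$ be a horizontal track from $a$ to $b$.
\begin{itemize}
\item[(i)] Every guard avoids $\pi(P)$, and lies on the same side of $\pi(P)$ as of $P$.
\item[(ii)] If a horizontal track $P'$ has ends $a'$ strictly above $a$ and $b'$ strictly above $b$, then $\pi(P)$ and $\pi(P')$ are disjoint.
\end{itemize}
\end{lemma}
\begin{proof}
For inner terminals $u,v$, consider $\sigma(a,v)+\sigma(u,b)-\sigma(a,b)-\sigma(u,v)$. A cut contributes $2$ if it separates $\{a,b\}$ from $\{u,v\}$. It contributes $-2$ if it separates $\{a,v\}$ from $\{u,b\}$, and $0$ otherwise. So $ab$ and $uv$ clash if there is a cut of the first kind and none of the second.

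For (i), say the guard $v$ is above $P$, and take $u=a^+$. The upper cut of $P$ is of the first kind. A cut of the second kind separates $a$ from $a^+$, so it is the upper cut of a track $R$ that starts at $a$. It has $a$ below it, and hence $v$ below it. So $R$ passes above $v$, and thus above $P$. Since $a$ is the only common point of $R$ and $P$, the track $R$ ends above $b$. Then $b$ is below the cut, a contradiction. Therefore $\pi(a^+,v)$ avoids $\pi(P)$, and $v$ is on the side of $a^+$. Guards below $P$ are handled with $a^-$.

For (ii), take $u=a'$ and $v=b'$. Again the upper cut of $P$ is of the first kind. A cut separating $a$ from $a'$ is horizontal and has $a$ below it. If $b'$ is below it, then so is $b$. So no cut is of the second kind.
\end{proof}

\begin{lemma}\label{lem:triple}
Let $P\ne P'$ be horizontal tracks and $Q$ a vertical track. No vertex of $H$ lies on all three of $\pi(P)$, $\pi(P')$ and $\pi(Q)$.
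\end{lemma}
\begin{proof}
Suppose that some vertex does. The union of the three geodesics consists of geodesics from that vertex, so it is a tree. It remains a tree in the disk.

Say $P$ is below $P'$ at $x=0$. By Lemmas~\ref{lem:tracks}(b) and~\ref{lem:sides}(i), some guard lies above $\pi(P)$, below $\pi(P')$, and to the left of $\pi(Q)$. A tree does not separate the plane, so this guard can be joined to the boundary of the disk without meeting the tree. The boundary point reached lies on the same three sides. So it is on the left side of $\Sigma$, strictly above the left end of $P$ and strictly below the left end of $P'$.

The guard to the right of $Q$ shows likewise that $P'$ ends strictly above $P$. By Lemma~\ref{lem:sides}(ii), $\pi(P)$ and $\pi(P')$ are disjoint, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For a horizontal track $P$ and a vertical track $Q$, the ends of $\pi(P)$ and $\pi(Q)$ interleave on the disk. So the two geodesics share a vertex, and by Lemma~\ref{lem:disk} they share one in $H$. By Lemma~\ref{lem:triple} and its reflection, different pairs $(P,Q)$ give different vertices. Hence $H$ has at least $M^2=m^{4L}$ vertices.

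The graph $G$ has at most $CmB^L\le CB^{L+1}$ terminals, for a constant $C\ge5$. The theorem is trivial for bounded $\kappa$, so let $\kappa$ be large and set
\[
L=\Bigl\lceil\sqrt{\log\kappa/\log\log\kappa}\Bigr\rceil,\qquad
m=\Bigl\lfloor(\kappa/C)^{1/(L+1)}/(L+2)\Bigr\rfloor .
\]
Then $G$ has at most $\kappa$ terminals, and $\e\le\kappa^{-2}\le1/(25M)\le1/(4D)$. Moreover,
\[
m^L\ge(\kappa/C)^{L/(L+1)}/(2L+4)^L=\kappa/\Psi(\kappa)^{O(1)}.
\]

Join $\lfloor k/\kappa\rfloor$ copies of $G$ in a chain by very long edges, and add pendant terminals until there are exactly $k$. The argument above applies to each copy. It finds $m^{4L}$ vertices of the emulator within distance $2D$ of the terminals of that copy, so different copies give different vertices. The total is at least $k\kappa^3/\Psi(\kappa)^{O(1)}$.
\end{proof}

\small
\begin{thebibliography}{BKM+26}

\bibitem[AG06]{AG} I.~Abraham and C.~Gavoille. Object location using path separators. \emph{PODC}, 2006.

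\bibitem[AGMW18]{AGMW} A.~Abboud, P.~Gawrychowski, S.~Mozes, and O.~Weimann. Near-optimal compression for the planar graph metric. \emph{SODA}, 2018.

\bibitem[AST90]{AST} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J.\ Amer.\ Math.\ Soc.}, 1990.

\bibitem[BKM+26]{Bhore} S.~Bhore, S.~Kisfaludi-Bak, L.~Milenkovi\'c, C.~D.~T\'oth, K.~W\k{e}grzycki, and S.~Wong. Euclidean noncrossing Steiner spanners of nearly optimal sparsity. arXiv:2602.17801, 2026.

\bibitem[BRS+04]{BRSSS} J.~Balogh, O.~Regev, C.~Smyth, W.~Steiger, and M.~Szegedy. Long monotone paths in line arrangements. \emph{Discrete Comput.\ Geom.}, 32:167--176, 2004.

\bibitem[CC25]{CC} H.-C.~Chang and J.~Conroy. Distance approximating minors for planar and minor-free graphs. arXiv:2509.17226, 2025.

\bibitem[CGH16]{CGH} Y.~K.~Cheung, G.~Goranci, and M.~Henzinger. Graph minors for preserving terminal distances approximately: lower and upper bounds. \emph{ICALP}, 2016.

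\bibitem[CKT22]{CKT} H.-C.~Chang, R.~Krauthgamer, and Z.~Tan. Almost-linear $\e$-emulators for planar graphs. \emph{STOC}, 2022.

\bibitem[CO20]{CO} H.-C.~Chang and T.~Ophelders. Planar emulators for Monge matrices. \emph{CCCG}, 2020.

\bibitem[Fre87]{Fre} G.~N.~Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM J.\ Comput.}, 1987.

\bibitem[GHP20]{GHP} G.~Goranci, M.~Henzinger, and P.~Peng. Improved guarantees for vertex sparsification in planar graphs. \emph{SIAM J.\ Discrete Math.}, 2020.

\bibitem[GW01]{GW} B.~G\"artner and E.~Welzl. A simple sampling lemma: analysis and applications in geometric optimization. \emph{Discrete Comput.\ Geom.}, 2001.

\bibitem[HW87]{HW} D.~Haussler and E.~Welzl. $\e$-nets and simplex range queries. \emph{Discrete Comput.\ Geom.}, 1987.

\bibitem[KNZ14]{KNZ} R.~Krauthgamer, H.~L.~Nguyen, and T.~Zondiner. Preserving terminal distances using minors. \emph{SIAM J.\ Discrete Math.}, 2014.

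\bibitem[LP19]{LP} J.~Li and M.~Parter. Planar diameter via metric compression. \emph{STOC}, 2019.

\bibitem[LT79]{LT} R.~J.~Lipton and R.~E.~Tarjan. A separator theorem for planar graphs. \emph{SIAM J.\ Appl.\ Math.}, 1979.

\bibitem[LTZ25]{LTZ} G.~Z.~Li, Z.~Tan, and T.~Zhang. Paths and intersections: exact emulators for planar graphs. arXiv:2507.09620, 2025.

\bibitem[Mat91]{Mat} J.~Matou\v{s}ek. Lower bounds on the length of monotone paths in arrangements. \emph{Discrete Comput.\ Geom.}, 6:129--134, 1991.

\bibitem[Tho04]{Tho} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J.\ ACM}, 2004.

\end{thebibliography}

\end{document}
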